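\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\pt}{\tilde\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ex}[1]{\left\langle #1\right\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Nonlinear response of the random conductance model]{Nonlinear response of the random conductance model: extrapolation and the first singular term}
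\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13cm}
\small
\noindent{\bf Abstract.}
A random walk among i.i.d.\ uniformly elliptic conductances on $\Z^d$, $d\ge2$, is driven by a constant force $\lambda$. The Einstein relation gives the linear term of its velocity at $\lambda=0$. We determine how far the Taylor expansion continues. At any ellipticity contrast the velocity is of class $C^d$ near the origin, and it is not of class $C^{d+1}$ unless the conductances are constant. We identify the first singular term, which is of order $|\lambda|^{d+1}$ for odd $d$ and $|\lambda|^{d+1}\log|\lambda|$ for even $d$. This yields the optimal rate in the Einstein relation and the strict monotonicity of the velocity for weak forces. We also expand the steady state up to its first singular term. The proof carries the regularization and Richardson extrapolation of Gloria and Habibi over from correctors to steady states.

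\vspace{10pt}
\noindent{\bf Keywords:} random conductances, Einstein relation, nonlinear response, steady state, Richardson extrapolation, regeneration times.
\end{minipage}
\end{center}

\bigskip
\tableofcontents

\section{Introduction}

\noindent Response theory describes how a system in equilibrium reacts to a weak external force. Its first prediction is the Einstein relation, by which the mobility of a particle equals its diffusivity. Nonlinear response is concerned with the terms that follow. In a disordered medium correlations decay only algebraically in time \cite{EMDB}, and this is expected to prevent the response from being a power series in the force. Leitmann and Franosch \cite{LF} indeed found a non-analytic response for the planar lattice Lorentz gas, by a computation at first order in the density of obstacles.

\medskip
\noindent We study this question for the random conductance model. The edges of $\Z^d$ carry i.i.d.\ conductances $a$ with values in $[\alpha,\beta]\subset(0,\infty)$. Given a force $\lambda\in\R^d$, the walk $(X_t)_{t\ge0}$ starts at the origin and has generator $-\calL$, where
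\begin{equation}\label{eq:L}
\calL u(x):=\sum_{|e|=1}a(x,x+e)\,e^{\lambda\cdot e}\,\big(u(x)-u(x+e)\big).
\end{equation}
Its velocity and its steady state are the deterministic almost sure limits
\begin{equation}\label{eq:vnu}
v(\lambda):=\lim_{t\uparrow\infty}\frac{X_t}{t},\qquad
\nu^\lambda(f):=\lim_{t\uparrow\infty}\frac1t\int_0^tf\big(a(\cdot+X_s)\big)\,ds,
\end{equation}
where $f$ is a local function; see \cite{Shen,GGN} and Section~\ref{sec:reg}. With $\bar a$ the homogenized conductance, the Einstein relation reads $v(\lambda)=2\bar a\lambda+o(|\lambda|)$.

\medskip
\noindent A version of this relation on the time scale $|\lambda|^{-2}$ goes back to Lebowitz and Rost \cite{LR}. For the limits \eqref{eq:vnu} it was proved by Komorowski and Olla \cite{KO} for two-valued conductances in $d\ge3$, by Gantert, Mathieu and Piatnitski \cite{GMP} for reversible diffusions, and by Gantert, Guo and Nagel \cite{GGN} for the discrete-time form of \eqref{eq:L}. The steady state was expanded to first order in \cite{GGN} for $d\ge3$; see \cite{MP} for diffusions. Recently Bou-Rabee and Xu \cite{BX} obtained a quantitative Einstein relation for diffusions from resolvent estimates and quantitative homogenization. Berger, Gantert and Nagel \cite{BGN} showed that the speed of the discrete-time walk increases with the force at small contrast, and that it need not do so at large contrast. To our knowledge, for $d\ge2$ neither the optimal rate in the Einstein relation nor any term beyond the linear one has been established. We prove the following, without restriction on $\beta/\alpha$:
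\begin{enumerate}
\item the velocity is of class $C^d$ near $\lambda=0$;
\item the next term of its expansion is singular, explicit, and nonzero as soon as there is disorder;
\item the steady state has a Taylor expansion of order $d-1$, followed by an explicit singular term.
\end{enumerate}
In the physical dimensions the result takes the form
\[
v(\lambda)=2\bar a\lambda+P_3(\lambda)+
\left\{\begin{array}{lcl}
\frac{1}{\pi\bar a}\,Q(\lambda)\log|\lambda|+o(|\lambda|^3)&:&d=2,\\[1mm]
\frac{1}{2\pi\bar a}\,Q(\lambda)\,|\lambda|+o(|\lambda|^4)&:&d=3,
\end{array}\right.
\]
where $P_3$ and $Q$ are homogeneous cubic polynomials.

\medskip
\noindent Here is the method. No formula is available for $\nu^\lambda$, so we add a zero-order term and consider
\[
v_T(\lambda):=\ex{(1+T\calL)^{-1}\mathfrak d},
\]
where $\mathfrak d$ is the local drift and $\ex\cdot$ the expectation over $a$. This quantity is holomorphic in $\lambda$ for $|\lambda|\ll T^{-1/2}$, and it is close to $v(\lambda)$ for $|\lambda|\gg T^{-1/2}$. Used as it stands it is too crude. Its linear term is off by at least a multiple of $|\lambda|/T$, which at $T\sim|\lambda|^{-2}$ already hides the cubic term.

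Gloria and Habibi \cite{GH} face the same kind of error in numerical homogenization. Building on \cite{GM,GNO}, they remove it by Richardson extrapolation in $T$, and for non-symmetric coefficients they write what is left as the product of a primal and a dual error. The resulting accuracy is of arbitrarily high order if there is a spectral gap, and saturates at $T^{-d/2}$ in random media. We apply their extrapolation to $v_T$, and meet both behaviors in the same problem. For $T\gg|\lambda|^{-2}$, regeneration of the walk plays the role of a gap of size about $|\lambda|^2$, and the extrapolations converge to $v(\lambda)$ at any prescribed order. For $T$ up to slightly more than $|\lambda|^{-2}$, the increment of the extrapolation from $T$ to $2T$ is a covariance of a primal and a dual field, which we compute to leading order. Summed over dyadic $T$, the leading terms give the singularity and the errors give a polynomial, up to a higher-order remainder.

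\medskip
\noindent Section~\ref{sec:main} states the results, introduces the extrapolation, and reduces the theorems to one proposition for each regime. The first proposition is proved in Section~\ref{sec:pde} by PDE arguments, and the second in Section~\ref{sec:reg} by regeneration.

\medskip
\noindent Our conventions are these:
\begin{itemize}
\item $d\ge2$, and $h:=|\lambda|$;
\item $b=(x,n)$ is the edge $\{x,x+e_n\}$, so that functions of edges are vector fields and $a$ is a diagonal matrix field;
\item $A^*$ is the transpose of $A$, and $\xi\cdot\xi'=\sum_i\xi_i\xi_i'$, both without complex conjugation;
\item a local function is a bounded measurable function of finitely many conductances, and a function $f$ of $a$ is identified with the stationary field $f(x):=f(a(\cdot+x))$;
\item $\lesssim$ hides a constant which may depend on $d$, $\alpha$, $\beta$, the local function $f$, and fixed parameters such as $\e,k,p$, but never on $T$ or $\lambda$;
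\item $C_d$ is a constant depending only on $d$, whose value may change from line to line.
\end{itemize}

\section{Steady states, correctors, and Richardson extrapolation}\label{sec:main}

\subsection{The medium at equilibrium}

Set
\[
\nabla_iu(x):=u(x+e_i)-u(x),\qquad D_iu(x):=e^{-\lambda_i}u(x+e_i)-e^{\lambda_i}u(x),\qquad \eta_i:=2\sinh\lambda_i,
\]
and $\mathfrak d(x):=\sum_{|e|=1}a(x,x+e)e^{\lambda\cdot e}\,e$. These definitions make sense for $\lambda\in\C^d$, and
\begin{equation}\label{eq:div}
\calL=D^*a\nabla,\qquad \xi\cdot\mathfrak d=-D^*a\xi,\qquad D1=-\eta,\qquad \calL^*1=-\nabla^*a\eta .
\end{equation}
We write $\calL_0:=\nabla^*a\nabla$ and $G^0_T:=(T^{-1}+\calL_0)^{-1}$.

Let $a'$ be an independent copy of $a$, let $a^b$ be obtained from $a$ by replacing $a(b)$ with $a'(b)$, and put $F^b:=F(a^b)$. Burkholder's and Minkowski's inequalities give, for $2\le p<\infty$ and $F\in L^p$,
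\begin{equation}\label{eq:ES}
\ex{|F-\ex F|^p}^{\frac2p}\lesssim\sum_b\ex{|F-F^b|^p}^{\frac2p}.
\end{equation}
Order the edges lexicographically, let $\mathcal F_b$ be generated by the $a(b')$ with $b'\le b$, and set $\Delta_bF:=\ex{F-F^b\,|\,\mathcal F_b}$. The $\Delta_b$ are mutually orthogonal projections in $L^2$, and $F-\ex F=\sum_b\Delta_bF$ for local $F$. By density, for all $F,F'\in L^2$,
\begin{equation}\label{eq:cov}
\ex{FF'}-\ex F\ex{F'}=\sum_b\ex{\Delta_bF\,\Delta_bF'}.
\end{equation}

The regularized correctors are $\phi_{T,j}:=-G_T^0\nabla^*ae_j$. We collect them in a vector $\phi_T$, and denote by $\Phi_T$ the matrix field with entries $\delta_{nj}+\nabla_n\phi_{T,j}$. Its $n$-th row at $x$ is written $\Phi_T(b)$, where $b=(x,n)$. Subtracting the equations for $a$ and $a^b$ gives
\begin{equation}\label{eq:phib}
\phi_T-\phi_T^b=-G_T^0\nabla^*(a-a^b)\Phi^b_T .
\end{equation}
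As $T\uparrow\infty$, $\Phi_T$ converges in every $L^p$, $p<\infty$, to a stationary field $\Phi$; see \cite{GO} or Lemma~\ref{lem:corr} below. By the symmetries of the lattice, $\ex{a\Phi}=\bar a\,\mathrm{Id}$ with $\bar a\in[\alpha,\beta]$.

\begin{defi}[Effective disorder]
For an edge $b$ and a local function $f$, set
\[
\zeta(b):=\ex{(a(b)-a'(b))\,\Phi(b)\otimes\Phi^b(b)\,\big|\,\mathcal F_b}\in\R^{d\times d},\qquad
\zeta^f(b):=\sum_{y\in\Z^d}\Delta_bf(y).
\]
For a stationary function $F$ of edges, let $\calM(F):=\sum_{n=1}^d\ex{F(0,n)}$.
\qed
\end{defi}

\noindent The same kind of martingale increment governs the fluctuations of the effective conductance in \cite{BSW}; compare also \cite{MoO}.

\begin{lemma}\label{lem:zeta}
The matrix $\zeta(b)$ is symmetric. If the conductances are not constant, then $\ex{(a(b)-\ex{a(b)})\tr\zeta(b)}>0$.
\end{lemma}

\begin{proof}
Let $\Gamma:=(\nabla G^0_T\nabla^*)(b,b)$. The energy identity gives $a(b)\Gamma^2\le\Gamma$, so $0\le\Gamma\le1/a(b)$. By \eqref{eq:phib},
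\[
\Phi_T(b)=\big(1-(a(b)-a'(b))\Gamma\big)\Phi^b_T(b),
\]
and the factor lies in $[\alpha/\beta,\beta/\alpha]$. In the limit, $\Phi(b)$ and $\Phi^b(b)$ are proportional with a factor in the same interval. Hence $\zeta(b)$ is symmetric. Exchanging $a(b)$ and $a'(b)$ yields
\[
\ex{(a(b)-\ex{a(b)})\tr\zeta(b)}=\tfrac12\ex{(a(b)-a'(b))^2\,\Phi(b)\cdot\Phi^b(b)}.
\]
The event $\{\Phi(b)\ne0\}$ has positive probability since $\ex{\Phi(b)}=e_n$. It is almost surely unchanged when $a(b)$ is resampled, and is therefore independent of $(a(b),a'(b))$. So the right-hand side is positive.
\end{proof}

\subsection{Expansion of the velocity and of the steady state}

The singularities are described by the function
\[
\omega_d(h):=\frac{h^{d-2}}{(4\pi)^{d/2}}\times
\left\{\begin{array}{lcl}
\Gamma(1-\frac d2)&:&d\text{ odd},\\[1mm]
\frac{(-1)^{d/2}}{(d/2-1)!}\log h^2&:&d\text{ even}.
\end{array}\right.
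\]

\begin{theo}\label{th:v}
Let the conductances be i.i.d.\ with values in $[\alpha,\beta]$, and define the cubic map
\[
Q(\lambda):=\calM\Big((\lambda\cdot\zeta\lambda)\,\zeta\lambda-\frac{|\lambda|^2}{d}\,\zeta^2\lambda\Big).
\]
There is an odd polynomial map $P$ of degree at most $d+1$, with linear part $2\bar a\lambda$, such that
\begin{equation}\label{eq:thv}
v(\lambda)=P(\lambda)-\frac2{\bar a}\,\omega_d(|\lambda|)\,Q(\lambda)+\calR(\lambda).
\end{equation}
The remainder is real analytic in a punctured neighborhood of the origin, and for all $\vartheta<\frac12$ and $n\ge0$,
\begin{equation}\label{eq:rem}
|\partial_\lambda^n\calR(\lambda)|\lesssim|\lambda|^{d+1+\vartheta-n}\qquad\text{as }\lambda\to0.
\end{equation}
If the conductances are not constant, $\ell\cdot Q(\ell)$ has positive average over the unit sphere.
\end{theo}

\begin{theo}\label{th:nu}
In the same setting, for every local function $f$ there is a polynomial $P_f$ of degree at most $d$, with $P_f(0)=\ex f$, such that for all $\vartheta<\frac12$,
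\begin{equation}\label{eq:thnu}
\nu^\lambda(f)=P_f(\lambda)-\frac2{\bar a}\,\omega_d(|\lambda|)\,\calM\big(\zeta^f\,\lambda\cdot\zeta\lambda\big)+O(|\lambda|^{d+\vartheta})\qquad\text{as }\lambda\to0.
\end{equation}
If the conductances are not constant, the singular term does not vanish identically for $f=a(0,e_1)$.
\end{theo}

\begin{corollary}\label{cor}
In a neighborhood of the origin the following holds.
\begin{itemize}
\item[(i)] We have $|v(\lambda)-2\bar a\lambda|\lesssim|\lambda|^3\,|\log|\lambda||$ for $d=2$, and $|v(\lambda)-2\bar a\lambda|\lesssim|\lambda|^3$ for $d\ge3$.
\item[(ii)] The velocity is of class $C^d$, and $(v(\lambda)-v(\lambda'))\cdot(\lambda-\lambda')\ge\bar a|\lambda-\lambda'|^2$.
\item[(iii)] If the conductances are not constant, $v$ has no Taylor expansion of order $d+1$ at the origin. In particular the logarithm in \emph{(i)} cannot be removed.
\end{itemize}
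\end{corollary}

\begin{rem}
The walk studied in \cite{GGN,BGN} is the jump chain of $X$. With $\pi:=\sum_ea(0,e)e^{\lambda\cdot e}$, its velocity is $v(\lambda)/\nu^\lambda(\pi)$ and its steady state is $f\mapsto\nu^\lambda(\pi f)/\nu^\lambda(\pi)$. By Theorems~\ref{th:v} and~\ref{th:nu}, these have Taylor expansions of order $d$ and $d-1$. In particular the first-order expansion of the steady state in \cite{GGN} extends to $d=2$. We do not claim (iii) for the jump chain, where two singular terms compete.
\qed
\end{rem}

\begin{rem}
For $d\ge3$ the exponent in (i) cannot be improved in general, since $v(\lambda)=\bar a\eta$ for constant conductances. The threshold $\frac12$ for $\vartheta$ comes from the proof and is not claimed to be optimal. Degenerate conductances and the continuum models of \cite{GMP,BX} are not treated here.
\qed
\end{rem}

\subsection{Regularization and extrapolation}

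Let $\Pi_T:=(1+T\calL)^{-1}$ and $G_T:=T\,\Pi_T$, and set
\[
\nu_T(f):=\ex{\Pi_Tf},\qquad v_T:=\nu_T(\mathfrak d).
\]
The dependence on $\lambda$ is left implicit. We extrapolate as in \cite[Definition~2]{GH}.

\begin{defi}[Richardson extrapolation]
For a family $(F_T)_T$, put $F_{T,1}:=F_T$ and
\[
F_{T,k+1}:=\frac{2^kF_{2T,k}-F_{T,k}}{2^k-1}\qquad(k\ge1).
\]
\end{defi}

\noindent Thus $F_{T,k}$ is a linear combination of $F_T,\dots,F_{2^{k-1}T}$, with coefficients depending only on $k$. It preserves constants and annihilates $T^{-1},\dots,T^{-(k-1)}$. Consequently, if $\mu\mapsto F_{1/\mu}$ extends holomorphically to $|\mu|<\mu_0$, with bound $M$ and with value $F_\infty$ at $\mu=0$, then
\begin{equation}\label{eq:rich}
|F_{T,k}-F_\infty|\lesssim M(\mu_0T)^{-k}\qquad\text{for }T\ge2/\mu_0.
\end{equation}
Induction on $k$ shows that $\Pi_{T,k}=\Pi_T\Pi_{2T}\cdots\Pi_{2^{k-1}T}$. Since $\calL G_{T,k}=1-\Pi_{T,k}$, we obtain the following identities between rational functions of $\calL$:
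\begin{equation}\label{eq:incr}
\Pi_{2T,k}-\Pi_{T,k}=-(2^k-1)T\,\calL\,\Pi_{T,k+1},\qquad G_{2T,k}-G_{T,k}=(2^k-1)T\,\Pi_{T,k+1}.
\end{equation}

A bar on an operator means that $a$ is replaced by $\bar a$. The singular terms come from
\begin{equation}\label{eq:w}
\begin{aligned}
\xi\cdot w_T&:=-\sum_{i,j}\calM\big((\zeta\eta)_i(\zeta\xi)_j\big)\,(\nabla_i\bar G_TD_j^*)(0,0),\\
w^f_T&:=\sum_i\calM\big((\zeta\eta)_i\,\zeta^f\big)\,(\nabla_i\bar G_T)(0,0).
\end{aligned}
\end{equation}
To treat both theorems together, we let $(\rho_T,n_*)$ stand for either of the pairs
\[
\big(v_T-w_T,\ d+1\big),\qquad\big(\nu_T(f)-w_T^f,\ d\big).
\]

\begin{defi}[Admissible parameters]
Let $\e>0$ be small in terms of $d$. The pair $(T,\lambda)$ is admissible if $T\ge T_0$ and
\[
\text{either}\quad\lambda\in\R^d,\ |\lambda|\le AT^{-\frac12+\e},\qquad\text{or}\quad\lambda\in\C^d,\ |\lambda|\le AT^{-\frac12-\e}.
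\]
Here $A\ge1$ is any fixed constant and $T_0$ is large in terms of $A,\e,d,\alpha,\beta$. Up to a change of $A$ and $T_0$, multiplying $T$ by a bounded power of $2$ preserves admissibility.
\qed
\end{defi}

\begin{prop}\label{prop:short}
For admissible $(T,\lambda)$ the operator $1+T\calL$ is invertible on $\ell^\infty(\Z^d)$, and $\rho_T$ is holomorphic on $\{|\lambda|<AT^{-1/2-\e}\}$. For all $k\ge2d+1$,
\begin{equation}\label{eq:short}
|\rho_{2T,k}-\rho_{T,k}|\lesssim T^{-\frac{n_*}2-\frac14+C_d\e}.
\end{equation}
Moreover
\begin{equation}\label{eq:lin}
|v_T-\bar a\eta|\lesssim|\lambda|\,T^{-\frac12+C_d\e}.
\end{equation}
\end{prop}

\begin{prop}\label{prop:long}
Let $\e\in(0,1)$ and $k\ge1$, and let $\lambda\in\R^d$ with $h=|\lambda|>0$ small enough. The limits \eqref{eq:vnu} exist, and
\begin{equation}\label{eq:long}
|v_{T,k}-v(\lambda)|+|\nu_{T,k}(f)-\nu^\lambda(f)|\lesssim h^{-C_d}\,(h^{2+\e}T)^{-k}\qquad\text{for }T\ge2h^{-2-\e}.
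\end{equation}
Moreover $v$ extends holomorphically to $\{\lambda'\in\C^d:|\lambda'-\lambda|<h^{1+\e}\}$, where $|v|\lesssim h^{-C_d}$.
\end{prop}

\noindent It is essential that the exponents $C_d$ do not depend on $k$, because we shall take $k$ much larger than $1/\e$.

\subsection{From the extrapolations to the expansion}

\begin{proof}[Proof of Theorems~\ref{th:v} and~\ref{th:nu}]
We first expand the explicit terms \eqref{eq:w}, and then sum the increments \eqref{eq:short}.

\step{1} Expansion of $w_\infty$ and $w^f_\infty$.

\noindent Let $g_z:=(z+\nabla^*\nabla)^{-1}\delta_0$. Conjugating $\bar\calL$ by $e^{\lambda\cdot x}$ gives
\begin{equation}\label{eq:Gbar}
\bar G_T(x,y)=\bar a^{-1}e^{\lambda\cdot(y-x)}g_z(y-x),\qquad z=\sum_i(2\cosh\lambda_i-2)+\frac1{\bar aT}.
\end{equation}
Let $\lambda\ne0$ be real. Since $|g_z|\le1/\operatorname{Re}z$, the quantities $w_T$ and $w_T^f$ are holomorphic in $\mu=1/T$ for $|\mu|<\bar ah^2/2$, and are $O(h^{-2})$ there. We denote by $w_\infty,w_\infty^f$ their values at $\mu=0$. By \eqref{eq:rich}, they satisfy the analogue of \eqref{eq:long}.

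The function $g_z(x)$ is the Laplace transform of a product of Bessel functions. For fixed $x$ and $t\uparrow\infty$,
\[
\prod_ie^{-2t}I_{x_i}(2t)=(4\pi t)^{-\frac d2}\Big(1-\frac{4|x|^2-d}{16t}+O(t^{-2})\Big).
\]
Up to an entire function, $\int_1^\infty e^{-zt}t^{-s}dt$ equals $\Gamma(1-s)z^{s-1}$ if $s$ is not an integer, and $\frac{(-1)^s}{(s-1)!}z^{s-1}\log z$ if $s$ is a positive integer. The Laplace transform of a function which is $O((1+t)^{-d/2-2})$ is a polynomial up to $O(z^{d/2+1}|\log z|)$. Therefore, as $z\downarrow0$,
\[
g_z(x)=(\text{polynomial in }z)+\omega_d(\sqrt z)\Big(1+\frac{z|x|^2}{2d}-\frac z8\Big)+O(z^{\frac d2+1}|\log z|).
\]
At $T=\infty$ the variable $z$ is an entire function of $\lambda$, and $z=h^2+O(h^4)$. By \eqref{eq:Gbar},
\begin{align*}
\bar a\,(\nabla_i\bar G_\infty D_j^*)(0,0)&=e^{-\lambda_i}g_z(e_j-e_i)-g_z(e_j)-e^{\lambda_j-\lambda_i}g_z(e_i)+e^{\lambda_j}g_z(0)\\
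&=(\text{entire})+\omega_d(h)\Big(\lambda_i\lambda_j-\frac{h^2}d\delta_{ij}\Big)+O(h^{d+1}|\log h|),\\
\bar a\,(\nabla_i\bar G_\infty)(0,0)&=e^{-\lambda_i}g_z(e_i)-g_z(0)=(\text{entire})-\omega_d(h)\lambda_i+O(h^d|\log h|).
\end{align*}
We insert this in \eqref{eq:w}, and use $\eta=2\lambda+O(h^3)$ and the symmetry of $\zeta$. It follows that $w_\infty$ and $w^f_\infty$ equal the singular terms of \eqref{eq:thv} and \eqref{eq:thnu}, up to a polynomial of degree at most $n_*$ without constant term and an error $O(h^{n_*+1}|\log h|)$.

\step{2} Summation over dyadic scales.

\noindent Let $\rho_\infty$ be $v(\lambda)-w_\infty$ or $\nu^\lambda(f)-w^f_\infty$. We claim that there is a polynomial $\mathcal P$ of degree at most $n_*$ such that
\begin{equation}\label{eq:rho}
|\rho_\infty(\lambda)-\mathcal P(\lambda)|\lesssim h^{n_*+\frac12-C_d\e}.
\end{equation}
Fix $\e$, and fix $k\ge2d+1$ so large that $k\e\ge C_d+d+2$, with $C_d$ as in \eqref{eq:long}. Set $T_j:=2^jT_0$ and $\delta_j:=\rho_{T_{j+1},k}-\rho_{T_j,k}$. Let $\delta_j^{(n)}$ be the homogeneous term of degree $n$ in the Taylor series of $\delta_j$ at $\lambda=0$. By \eqref{eq:short} and Cauchy's estimates on the ball of radius $T_j^{-1/2-\e}$,
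\begin{equation}\label{eq:coef}
|\delta_j^{(n)}(\lambda)|\lesssim T_j^{\frac{n-n_*}2-\frac14+C_d\e}\,h^n\qquad(0\le n\le n_*).
\end{equation}
These bounds are summable in $j$. We define $\mathcal P$ as the sum of all the $\delta_j^{(n)}$, $j\ge0$, $n\le n_*$, and of the Taylor polynomial of degree $n_*$ of $\rho_{T_0,k}$. For real admissible $(T_j,\lambda)$ we also have
\begin{equation}\label{eq:taylor}
\Big|\delta_j(\lambda)-\sum_{n\le n_*}\delta_j^{(n)}(\lambda)\Big|\lesssim T_j^{\frac14+C_d\e}\,h^{n_*+1}.
\end{equation}
For $h\le\frac12T_j^{-1/2-\e}$ this is again Cauchy's estimate. For larger $h$ we bound each term separately by \eqref{eq:short} and \eqref{eq:coef}.

Given a small real $\lambda$, choose $J$ with $h^{-2-2\e}\le T_J<2h^{-2-2\e}$. Then $(T_j,\lambda)$ is admissible for all $j\le J$. Summing \eqref{eq:taylor} over $j<J$ and \eqref{eq:coef} over $j\ge J$ gives
\[
|\rho_{T_J,k}(\lambda)-\mathcal P(\lambda)|\lesssim h^{n_*+\frac12-C_d\e}.
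\]
By \eqref{eq:long}, Step~1 and the choice of $k$, $|\rho_{T_J,k}-\rho_\infty|\lesssim h^{d+2}$. This proves \eqref{eq:rho}. A polynomial of degree at most $n_*$ is determined by \eqref{eq:rho}, so $\mathcal P$ depends neither on $\e$ nor on $k$.

Together with Step~1, this proves \eqref{eq:thnu}, and \eqref{eq:thv}--\eqref{eq:rem} for $n=0$. At $\lambda=0$ we have $\nu_T(f)=\ex f$ and $w_T^f=0$, whence $P_f(0)=\ex f$. The reflection $x\mapsto-x$ shows that $v$ is odd, and so is $P$. Finally, \eqref{eq:lin} at $T=T_J,\dots,2^{k-1}T_J$ and \eqref{eq:long} give $v(\lambda)=2\bar a\lambda+o(h)$, which identifies the linear part of $P$.

\step{3} Derivatives of the remainder.

\noindent By Proposition~\ref{prop:long}, $\calR$ is holomorphic and $O(h^{-C_d})$ on the complex ball of radius $h^{1+\e}$ about $\lambda$. (In the singular term we read $|\lambda'|^2$ as $\lambda'\cdot\lambda'$.) On the concentric real ball of radius $r:=h^{1+2\e}$, it differs from its Taylor polynomial of degree $m$ at $\lambda$ by $O(h^{m\e-C_d})$. For $m\ge n$ large, this polynomial is therefore $O(h^{d+1+\vartheta})$ on that ball. All norms on polynomials of degree at most $m$ are equivalent, so that
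\[
|\partial_\lambda^n\calR(\lambda)|\lesssim r^{-n}h^{d+1+\vartheta}.
\]
As $\e>0$ and $\vartheta<\frac12$ are arbitrary, \eqref{eq:rem} follows.

\step{4} Non-degeneracy.

\noindent For a symmetric matrix $\zeta$, with $|\zeta|^2=\tr\zeta^2$, the averages of $(\ell\cdot\zeta\ell)^2$ and $|\zeta\ell|^2$ over the unit sphere are $\frac{(\tr\zeta)^2+2|\zeta|^2}{d(d+2)}$ and $\frac{|\zeta|^2}d$. The average of $\ell\cdot Q(\ell)$ is thus
\[
\frac{\calM\big(d\,(\tr\zeta)^2+(d-2)|\zeta|^2\big)}{d^2(d+2)},
\]
which is positive by Lemma~\ref{lem:zeta}. For $f=a(0,e_1)$ and $b=(x,n)$ we have $\zeta^f(b)=(a(b)-\ex{a(b)})\delta_{n1}$. The same lemma gives $\calM(\zeta^f\tr\zeta)>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Item (i) is read off \eqref{eq:thv}. The derivatives of order at most $d$ of $v-P$ tend to zero at the origin. So $v$ is of class $C^d$, with derivative $2\bar a\,\mathrm{Id}$ at the origin, and (ii) follows.

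If $v$ had a Taylor expansion of order $d+1$, then $\omega_d(|\lambda|)Q(\lambda)$ would be a polynomial up to $o(|\lambda|^{d+1})$. For even $d$ the logarithm excludes this. For odd $d$ this function is positively homogeneous of degree $d+1$, so it would be a homogeneous polynomial of even degree. It is also odd and nonzero, a contradiction.
\end{proof}

\section{Estimates on the diffusive time scale via PDE analysis}\label{sec:pde}

\noindent Throughout this section $(T,\lambda)$ is admissible. A random kernel $K(x,y)$ is stationary if shifting the conductances shifts both arguments. For such kernels, with scalar or tensor values, we set
\[
\|K\|_{r,p}:=\Big(\sum_y\ex{|K(0,y)|^p}^{\frac rp}\Big)^{\frac1r}.
\]
This norm is invariant under transposition. By H\"older's and Young's inequalities,
\begin{equation}\label{eq:young}
\|K_1\cdots K_n\|_{r,p}\le\prod_i\|K_i\|_{r_i,np}\qquad\text{if}\quad1-\tfrac1r=\sum_i\big(1-\tfrac1{r_i}\big).
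\end{equation}
We write $\|K\|_r\prec M$ if $\|K\|_{r,p}\lesssim T^{C_d\e}M$ for every $p<\infty$. For a stationary field, $u\prec M$ means $\ex{|u(0)|^p}^{1/p}\lesssim T^{C_d\e}M$ for every $p<\infty$. Thus $\|K\|_1\prec M$ and $u\prec M'$ imply $Ku\prec MM'$. Note also that
\[
\|D-\nabla\|_1+|\eta|\prec T^{-\frac12}.
\]
We denote by $\delta u$ the stationary kernel $(x,b)\mapsto u(x)-u^b(x)$. By \eqref{eq:ES}, $\|\delta u\|_2\prec M$ implies $u-\ex u\prec M$.

\subsection{Bounds on the regularized resolvent}

We use two known results on $\calL_0$. The first is the heat kernel bound \cite{CKS,SZh}, valid for all conductances in $[\alpha,\beta]$:
\begin{equation}\label{eq:nash}
e^{-t\calL_0}(0,y)\lesssim(1+t)^{-\frac d2}\exp\big(-c|y|/\sqrt{1+t}\big),\qquad c=c(d,\alpha,\beta)>0.
\end{equation}
The second is \cite[Theorem~1]{MaO}. For i.i.d.\ conductances in $[\alpha,\beta]$, $d\ge2$ and $p<\infty$, the gradients of the Green function $G^0$ of $\calL_0$ satisfy
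\begin{equation}\label{eq:MO}
\ex{|\nabla G^0(0,y)|^p}^{\frac1p}\lesssim(1+|y|)^{1-d},\qquad\ex{|\nabla G^0\nabla^*(0,y)|^p}^{\frac1p}\lesssim(1+|y|)^{-d}.
\end{equation}

\begin{lemma}\label{lem:res}
Let $\Pi$ be $\Pi_T$ or $\Pi_T^*$, and let each of $\partial,\pt$ be $\nabla$ or $D$. Then
\begin{equation}\label{eq:Pir}
\|\Pi\|_r\prec T^{-\frac d2(1-\frac1r)}\qquad\text{if }1\le r\le2\text{ and }\tfrac d2(1-\tfrac1r)\le1,
\end{equation}
and
\begin{equation}\label{eq:Pigrad}
\|\partial\Pi\|_1\prec T^{-\frac12},\qquad\|\partial\Pi\|_2\prec T^{-1},\qquad\|\partial\Pi\pt^*\|_1\prec T^{-1}.
\end{equation}
\end{lemma}

\noindent The lemma covers constant conductances, hence $\bar\Pi$. By \eqref{eq:young}, \eqref{eq:Pir} and the inclusion $\ell^s\subset\ell^2$ for $s\le2$, a product of $n\ge1$ such resolvents, with $n\le C_d$, satisfies
\begin{equation}\label{eq:prod}
\|\Pi_1\cdots\Pi_n\|_2\prec T^{-\min\{n,\frac d4\}}.
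\end{equation}
Further factors may be inserted anywhere in the product at the price of their norms $\|\cdot\|_1$.

\begin{proof}
Estimate \eqref{eq:Pir} is deterministic. We deduce \eqref{eq:Pigrad} first for $\lambda=0$ and then by perturbation.

\step{1} Proof of \eqref{eq:Pir}.

\noindent Let $p_t^\lambda:=e^{-t\calL}$ and $V_\lambda(x):=\sum_ea(x,x+e)(e^{\lambda\cdot e}-1)$. Since $e^{\lambda\cdot x}\calL e^{-\lambda\cdot x}=\calL_0+V_\lambda$, the Feynman--Kac formula for the unbiased walk gives
\[
p_t^\lambda(0,y)=e^{\lambda\cdot y}\,E^0\Big[e^{-\int_0^tV_\lambda(X_s)ds};X_t=y\Big].
\]
For $r\ge1$ with $r|\lambda|\le1$ we have $r\operatorname{Re}V_\lambda\ge V_{r\operatorname{Re}\lambda}-Cr^2|\lambda|^2$. We apply H\"older's inequality with $r=1/\e$, and use $p_t^{r\operatorname{Re}\lambda}\le1$ and \eqref{eq:nash}:
\begin{equation}\label{eq:heat}
|p_t^\lambda(0,y)|\le e^{C|\lambda|^2t/\e}\,p^0_t(0,y)^{1-\e}\lesssim e^{C|\lambda|^2t/\e}(1+t)^{-\frac d2(1-\e)}e^{-c|y|/\sqrt{1+t}}.
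\end{equation}
In the complex case the first exponential is at most $e^{t/(2T)}$. In the real case it is bounded for $t\le T^{1-2\e}$. For real $\lambda$ and larger $t$, $p_t^\lambda$ is a Markov kernel, so $p_t^\lambda(0,y)\le\sup_xp^\lambda_{T^{1-2\e}}(x,y)\lesssim T^{-d/2+C_d\e}$. In both cases $\Pi_T=T^{-1}\int_0^\infty e^{-t/T}p_t^\lambda\,dt$ is well defined, and in the complex case it is holomorphic in $\lambda$. Integration in time gives
\[
|\Pi_T(0,y)|\lesssim T^{-1+C_d\e}(1+|y|)^{2-d}\qquad\text{for }|y|\le R:=T^{\frac12+4\e}.
\]
For $|y|>R$, put $s:=|y|/\sqrt T\ge T^{4\e}$ and split the integral at $t=Ts^{1/4}$. Before this time $|\lambda|^2t\lesssim s^{3/4}$ and $|y|/\sqrt{1+t}\gtrsim s^{7/8}$, and we use \eqref{eq:heat}. After it we use $|p^\lambda_t|\le e^{t/(2T)}$. This yields
\begin{equation}\label{eq:tail}
|\Pi_T(0,y)|\lesssim\exp\big(-\tfrac12(|y|/\sqrt T)^{\frac14}\big)\qquad\text{for }|y|>R.
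\end{equation}
The sum of \eqref{eq:tail} over $|y|>R$ is smaller than any power of $T^{-1}$, and \eqref{eq:Pir} follows.

In particular $\|\Pi\|_2\prec T^{-1/2}$. As $\|D-\nabla\|_1\prec T^{-1/2}$, it is enough to prove \eqref{eq:Pigrad} for $\partial=\pt=\nabla$.

\step{2} Proof of \eqref{eq:Pigrad} for $\lambda=0$.

\noindent Since $\calL_0G^0_T=1-\Pi$,
\[
T\nabla\Pi=\nabla G^0(1-\Pi),\qquad T\nabla\Pi\nabla^*=\nabla G^0\nabla^*-\nabla G^0\,\Pi\nabla^*.
\]
By \eqref{eq:tail}, $\Pi$ and its differences are negligible at distances larger than $2R$. We may therefore truncate $\nabla G^0$ and $\nabla G^0\nabla^*$ at distance $4R$. By \eqref{eq:MO}, the truncated kernels satisfy
\[
\|\nabla G^0\|_1\prec T^{\frac12},\qquad\|\nabla G^0\|_2\prec1,\qquad\|\nabla G^0\nabla^*\|_1\prec1.
\]
The first identity gives the first two bounds of \eqref{eq:Pigrad}. Since $\Pi$ is symmetric, they also hold for $\Pi\nabla^*$, and the second identity gives the third bound. The force $\lambda=0$ is admissible for every $\e$, so here the loss $T^{C_d\e}$ can be replaced by any positive power of $T$.

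\step{3} Proof of \eqref{eq:Pigrad} in general.

\noindent Set $S:=T^{1-4\e}$, $\kappa:=S^{-1}-T^{-1}$ and $B:=(D-\nabla)^*a$, so that $\calL=\calL_0+B\nabla$. The two forms of the resolvent identity give
\begin{align}
G_T\nabla^*&=(1+\kappa G_T)\,G_S^0\nabla^*-G_TB\,\nabla G_S^0\nabla^*,\label{eq:right}\\
(1+K)\nabla G_T&=\nabla G_S^0\,(1+\kappa G_T),\qquad K:=\nabla G_S^0B.\label{eq:left}
\end{align}
From \eqref{eq:right} and the previous steps, $\|G_T\nabla^*\|_1\prec T^{1/2}$ and $\|G_T\nabla^*\|_2\prec1$. By the last sentence of Step~2, $\|K\|_{1,p}\lesssim|\lambda|S^{(1+\e)/2}\lesssim T^{-\e/2}$ for all $p$. Iterating \eqref{eq:left},
\[
\nabla G_T=\sum_{n<N}(-K)^n\,\nabla G_S^0(1+\kappa G_T)+(-K)^N\nabla G_T.
\]
The last term is negligible for $N=N(\e)$ large, because $\|\nabla G_T\|_1\prec T$. Hence $\|\nabla G_T\|_1\prec T^{1/2}$ and $\|\nabla G_T\|_2\prec1$. Multiplying the same formula by $\nabla^*$ on the right gives $\|\nabla G_T\nabla^*\|_1\prec1$.
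\end{proof}

\subsection{Two-scale expansion of the resolvent}

The next lemma is standard (compare \cite{GO,GNO}); we include its short proof. Put $J:=a\Phi_T-\ex{a\Phi_T}$.

\begin{lemma}\label{lem:corr}
We have $\phi_T\prec1$, $\Phi_T\prec1$ and $\Phi_T-\Phi\prec T^{-1/2}$. If $f$ is a centered local function or an entry of $J$, then
\begin{equation}\label{eq:pot}
f=\nabla^*\sigma+\sigma_0\qquad\text{with stationary fields }\sigma\prec1,\ \sigma_0\prec T^{-\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:res} at $\lambda=0$. It gives $\Phi_T\prec1$ directly. By \eqref{eq:phib}, $\|\delta\phi_T\|_2\prec1$ and $\|\delta\Phi_T\|_1\prec1$. As $\ex{\phi_T}=0$, we get $\phi_T\prec1$. Next, $\phi_{2T}-\phi_T=(2T)^{-1}G_T^0\phi_{2T}$, so $\Phi_{2T}-\Phi_T\prec T^{-1/2}$. We sum this over dyadic scales.

In both cases of the second statement, $\ex f=0$ and $\|\delta f\|_1\prec1$. With $\Pi^\circ:=(1+T\nabla^*\nabla)^{-1}$, take $\sigma:=T\nabla\Pi^\circ f$ and $\sigma_0:=\Pi^\circ f$. Then $\|\delta\sigma\|_2\prec1$ and $\|\delta\sigma_0\|_2\prec T^{-1/2}$, and \eqref{eq:ES} concludes.
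\end{proof}

\noindent From now on we treat the primal and the dual operator together. Let
\[
\calA:=\pt^*a\partial,\qquad\Pi:=(1+T\calA)^{-1},\qquad(\partial,\pt)=(\nabla,D)\ \text{ or }\ (\partial,\pt)=(D,\nabla).
\]
Thus $\calA=\calL$ in the first case and $\calA=\calL^*$ in the second.

\begin{lemma}\label{lem:2s}
For $|\xi|\le1$,
\begin{equation}\label{eq:source}
\xi-T\partial\Pi\pt^*a\xi-\Phi\xi\prec T^{-\frac12}.
\end{equation}
Moreover
\begin{equation}\label{eq:2s}
\|\Pi-\bar\Pi\|_1\prec T^{-\frac14},\qquad\|\Pi\pt^*-\bar\Pi\pt^*\Phi^*\|_1\prec T^{-\frac34}.
\end{equation}
\end{lemma}

\begin{proof}
Both statements follow from one estimate on the residual of the two-scale expansion.

\step{1} The residual.

\noindent Let $g$ be either a constant vector, or a deterministic vector-valued convolution kernel $g(x,y)$. In the second case all operators act on $x$ and all norms are $\|\cdot\|_1$. Set
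\begin{gather*}
N_1:=\|\nabla g\|+T^{-\frac12}\|g\|,\qquad N_2:=\|\nabla^2g\|+T^{-\frac12}N_1,\\
\mathcal E:=(T^{-1}+\calA)(\phi_T\cdot g)+\pt^*(a-\bar a)g .
\end{gather*}
Writing $O(M)$ for a term which is $\prec M$, we claim that
\begin{equation}\label{eq:resid}
\mathcal E=\nabla^*O(N_1)+O(N_2).
\end{equation}
By the discrete Leibniz rule and Lemma~\ref{lem:corr},
\begin{equation}\label{eq:leib}
g+\partial(\phi_T\cdot g)=\Phi_Tg+O(N_1).
\end{equation}
Since $\ex{a\Phi_T}-\bar a\,\mathrm{Id}\prec T^{-1/2}$, it follows that
\[
\mathcal E=T^{-1}\phi_T\cdot g+\pt^*(Jg)+\pt^*O(N_1).
\]
The last term is of the form \eqref{eq:resid}. For the others we use
\[
\nabla_n^*(J_{nj}g_j)=(\nabla_n^*J_{nj})\,g_j+J_{nj}(\cdot-e_n)\nabla_n^*g_j,\qquad\sum_n\nabla_n^*J_{nj}=-T^{-1}\phi_{T,j}.
\]
The term $T^{-1}\phi_T\cdot g$ cancels. What remains is a finite sum of products $\tilde J\tilde g$, where $\tilde J$ is a shifted entry of $J$, and $\tilde g$ is either $\nabla_n^*g_j$ or $O(|\lambda|)$ times a shift of $g_j$. In both cases $\|\tilde g\|\prec N_1$ and $\|\nabla\tilde g\|\prec N_2$. Decomposing $\tilde J$ by \eqref{eq:pot},
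\[
\tilde J\tilde g=\nabla^*(\sigma\tilde g)-\sum_n\sigma_n(\cdot-e_n)\nabla_n^*\tilde g+\sigma_0\tilde g,
\]
which proves \eqref{eq:resid}. By Lemma~\ref{lem:res} and $N_1\le T^{1/2}N_2$,
\begin{equation}\label{eq:err}
T\Pi\mathcal E=O(TN_2),\qquad T\partial\Pi\mathcal E=O(T^{\frac12}N_2).
\end{equation}

\step{2} Proof of \eqref{eq:source}.

\noindent Take $g=\xi$, so that $N_2\le T^{-1}$. The constant $\pt^*\bar a\xi$ vanishes if $\pt=\nabla$, and is annihilated by $\partial\Pi$ if $\partial=\nabla$. Hence \eqref{eq:err} reads $\partial(\phi_T\cdot\xi)+T\partial\Pi\pt^*a\xi\prec T^{-1/2}$. We conclude by \eqref{eq:leib} and Lemma~\ref{lem:corr}.

\step{3} Proof of \eqref{eq:2s}.

\noindent Let $\chi:=(1+\sqrt T\,\nabla^*\nabla)^{-1}$. Then $\|\nabla\chi\|_1\prec T^{-1/4}$ and $1-\chi=\nabla^*(\sqrt T\nabla\chi)$. By Lemma~\ref{lem:res},
\begin{equation}\label{eq:chi}
\|\Pi(1-\chi)\|_1\prec T^{-\frac14},\qquad\|\partial\Pi(1-\chi)\|_1\prec T^{-\frac34},
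\end{equation}
and likewise for $\bar\Pi$. Take $g:=\partial\bar\Pi\chi$. Convolution operators commute, so Lemma~\ref{lem:res} gives $\|g\|_1\prec T^{-1/2}$, $N_1\prec T^{-1}$ and $N_2\prec T^{-5/4}$. By the definition of $\mathcal E$,
\[
\bar\Pi\chi+\phi_T\cdot g=\Pi\chi+T\Pi\mathcal E .
\]
With \eqref{eq:err} and \eqref{eq:chi}, this gives the first bound in \eqref{eq:2s}. Applying $\partial$ and using \eqref{eq:leib}, we also get $\|\partial\Pi-\Phi\,\partial\bar\Pi\|_1\prec T^{-3/4}$. The second bound in \eqref{eq:2s} is the transpose of this estimate for the other choice of $(\partial,\pt)$.
\end{proof}

\subsection{Increments of the extrapolation}

Set $\gamma:=\frac{d+2}4\ge1$ and $m:=d+1$. Let $T_1,\dots,T_m$ be comparable to $T$, and put $\Pi_j:=(1+T_j\calA)^{-1}$. For $|\xi|\le1$ and a centered local function $f$, we iterate the regularized equation:
\[
u_0:=\pt^*a\xi+T^{-\frac12}f,\qquad u_j:=\Pi_ju_{j-1}\quad(1\le j\le m).
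\]
After $m$ steps, the dependence of the solution on a single conductance is explicit to leading order.

\begin{lemma}\label{lem:sens}
Let $\bar R:=\bar\Pi_m\cdots\bar\Pi_1$. For $b=(x,n)$,
\begin{equation}\label{eq:sens}
\Delta_bu_m(0)=\sum_j(\bar R\pt_j^*)(0,x)\,(\zeta(b)\xi)_j+T^{-\frac12}\bar R(0,x)\,\zeta^f(b)+r_b,
\end{equation}
where $\big(\sum_b\ex{|r_b|^2}\big)^{1/2}\prec T^{-\gamma-1/4}$. In the same norm, the other two terms of the right-hand side are $\prec T^{-\gamma}$.
\end{lemma}

\begin{proof}
We first prove a priori bounds on the $u_j$, and then identify the leading term.

\step{1} Induction on the number of resolvents.

\noindent Subtracting the equations for $a$ and $a^b$ gives
\[
u_j-u_j^b=\Pi_j\big(u_{j-1}-u^b_{j-1}-T_j\pt^*(a-a^b)\partial u_j^b\big).
\]
Hence, for $1\le l\le m$,
\begin{multline}\label{eq:duh}
u_l-u_l^b=\Pi_l\cdots\Pi_1\Big(\pt^*(a-a^b)(\xi-T_1\partial u_1^b)+T^{-\frac12}(f-f^b)\Big)\\
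-\sum_{j=2}^lT_j\,\Pi_l\cdots\Pi_j\pt^*(a-a^b)\partial u_j^b .
\end{multline}
By \eqref{eq:pot} and Lemma~\ref{lem:res}, $\partial\Pi_1f\prec T^{-1}$. Together with \eqref{eq:source}, this gives
\begin{equation}\label{eq:u1}
\xi-T_1\partial u_1-\Phi\xi\prec T^{-\frac12}.
\end{equation}
Let $\gamma_l:=\min\{\frac{l+1}2,\gamma\}\ge1$. By \eqref{eq:Pigrad} and \eqref{eq:prod},
\[
\|\Pi_l\cdots\Pi_j\pt^*\|_2\prec T^{-\gamma_{l-j+1}},\qquad T^{-\frac12}\|\Pi_l\cdots\Pi_1\|_2\prec T^{-\gamma_l}.
\]
We show by induction that $u_l-\ex{u_l}\prec T^{-\gamma_l}$. Since $a^b$ has the law of $a$, the first line of \eqref{eq:duh} contributes $\prec T^{-\gamma_l}$ to $\|\delta u_l\|_2$.

For the second line, note that $\partial u_j=\partial\Pi_j(u_{j-1}-\ex{u_{j-1}})$. Indeed $\nabla\Pi_j1=0$ in the primal case, and all the $u_j$ are centered in the dual case. The induction hypothesis gives $\partial u_j\prec T^{-1/2-\gamma_{j-1}}$ for $2\le j\le l$. The $j$-th term of the sum thus contributes $\prec T^{-s}$, with
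\begin{equation}\label{eq:expo}
s=\gamma_{l-j+1}+\gamma_{j-1}-\tfrac12\ \ge\ \min\big\{\tfrac{l+1}2,\ \gamma+\tfrac12\big\}\ \ge\ \gamma_l .
\end{equation}
By \eqref{eq:ES}, the induction closes.

\step{2} The leading term.

\noindent For $l=m$, \eqref{eq:expo} shows that the second line of \eqref{eq:duh} is $\prec T^{-\gamma-1/2}$ in $\|\cdot\|_2$. By \eqref{eq:u1}, we may replace $\xi-T_1\partial u_1^b$ by $\Phi^b\xi$ with an error of the same size. Next we replace the resolvents by their homogenized versions one at a time, using \eqref{eq:2s}. At least $m-2\ge\frac d4$ factors remain available for \eqref{eq:prod}, so that
\[
\|\Pi_m\cdots\Pi_1\pt^*-\bar R\pt^*\Phi^*\|_2+T^{-\frac12}\|\Pi_m\cdots\Pi_1-\bar R\|_2\prec T^{-\gamma-\frac14}.
\]
Finally, $f-f^b$ is supported at bounded distance from $x$, and $\|\nabla\bar R\|_2\prec T^{-\gamma}$. So in $T^{-1/2}\bar R(f-f^b)(0)$ we may replace $\bar R(0,y)$ by $\bar R(0,x)$, with an error $\prec T^{-\gamma-1/2}$. Taking the conditional expectation given $\mathcal F_b$ yields \eqref{eq:sens}. The last assertion follows from the bounds of Step~1 for $\bar R\pt^*$ and $\bar R$.
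\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
Invertibility and holomorphy were obtained in Step~1 of the proof of Lemma~\ref{lem:res}. We use freely that $\ex{u'\,Ku}=\ex{(K^*u')\,u}$ for stationary fields and kernels.

\step{1} Proof of \eqref{eq:lin}.

\noindent By \eqref{eq:div}, $\xi\cdot v_T=-\ex{a\xi\cdot D\Pi_T^*1}$ and $-D\Pi_T^*1=\eta-TD\Pi_T^*\nabla^*a\eta$. By \eqref{eq:source} in the dual case, the latter differs from $\Phi\eta$ by a field $\prec|\eta|T^{-1/2}$. It remains to recall that $\ex{a\Phi}=\bar a\,\mathrm{Id}$.

\step{2} Proof of \eqref{eq:short} for $k=2m-1=2d+1$.

\noindent Write $\Pi_{T,k+1}=R''R'$, where $R'$ and $R''$ are products of $m$ resolvents each. Let $u_0:=D^*a\xi+T^{-1/2}f$, with $f$ centered. By \eqref{eq:incr} and \eqref{eq:div},
\begin{equation}\label{eq:pd}
\nu_{2T,k}(u_0)-\nu_{T,k}(u_0)=(2^k-1)T\ex{u'u},\qquad u:=R'u_0,\quad u':=(R'')^*\nabla^*a\eta .
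\end{equation}
The dual field $u'$ is centered, so $\ex{u'u}$ is a covariance. We evaluate it by \eqref{eq:cov}. Lemma~\ref{lem:sens} applies to $u$ in the primal case, and to $u'$ in the dual case, where it carries the extra factor $|\eta|\prec T^{-1/2}$. The lexicographic order is translation invariant, so $\zeta$ and $\zeta^f$ are stationary. The sum over $x$ then composes the deterministic kernels, and
\begin{multline*}
\ex{u'u}=\sum_{i,j}\calM\big((\zeta\eta)_i(\zeta\xi)_j\big)(\nabla_i\bar\Pi_{T,k+1}D_j^*)(0,0)\\
+T^{-\frac12}\sum_i\calM\big((\zeta\eta)_i\zeta^f\big)(\nabla_i\bar\Pi_{T,k+1})(0,0)+O\big(T^{-\frac12-2\gamma-\frac14+C_d\e}\big).
\end{multline*}
We insert this in \eqref{eq:pd}, and use the second identity of \eqref{eq:incr} for $\bar G_T$ and the definition \eqref{eq:w}. As $2\gamma=\frac d2+1$, the family
\[
F_T:=-\xi\cdot(v_T-w_T),\qquad\text{respectively}\qquad F_T:=\nu_T(f)-w_T^f,
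\]
satisfies $|F_{2T,k}-F_{T,k}|\prec T^{-\frac{d+1}2-\frac14}$ (take $f=0$), respectively $|F_{2T,k}-F_{T,k}|\prec T^{-\frac d2-\frac14}$ (take $\xi=0$). Adding a constant to $f$ does not change the increments, so this is \eqref{eq:short}.

\step{3} Higher orders.

\noindent For $k>2d+1$, $\rho_{T,k}$ is a linear combination of the $\rho_{2^iT,2d+1}$ with $0\le i\le k-2d-1$, and its coefficients depend only on $k$. So \eqref{eq:short} follows from Step~2, with the same exponent.
\end{proof}

\section{Estimates beyond the diffusive time scale via regeneration}\label{sec:reg}

\noindent In this section $\lambda\in\R^d$, the number $h=|\lambda|>0$ is small, $\ell:=\lambda/h$ and $L:=|\log h|$. We call $x\cdot\ell$ the level of $x$. We fix $r_0\ge2$ such that $f$ depends only on edges contained in $\{|x|<r_0\}$. The constants $c,C$ are independent of $\lambda$.

\subsection{Regeneration times at small force}

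Let $(Z_n,U_n)_{n\ge1}$ be independent marks, independent of $a$. The unit vector $Z_n$ has law $q_\lambda(e)\propto e^{\lambda\cdot e}$, and $U_n$ is uniform on $[0,2\beta]$ and independent of $Z_n$. Set $Y_0:=0$ and
\[
Y_n:=Y_{n-1}+Z_n\,\mathbf 1\{U_n\le a(Y_{n-1},Y_{n-1}+Z_n)\}.
\]
Given $a$, this chain has transition matrix $\mathsf P=1-\calL/\Lambda$, where $\Lambda:=2\beta\sum_ee^{\lambda\cdot e}$. We obtain $X$ by running it with an independent Poisson clock of rate $\Lambda$. We write $P_x$ for its law from $x$ given $a$, and $\P$ for the joint law of $a$ and the marks.

Fix a unit vector $e_*$ of the lattice with $e_*\cdot\ell\ge d^{-1/2}$. A step is free if $Z_n=e_*$ and $U_n\le\alpha$. This has probability at least $c$, and moves the walk by $e_*$ whatever $a$ is.

The chain is lazy, and reversible for the weight $e^{2\lambda\cdot x}$. Its Dirichlet form is at least $\alpha$ times the one for $a\equiv1$. By the conjugation used in \eqref{eq:Gbar}, the spectrum of $\calL$ in the weighted space lies above $\alpha h^2$. So $\mathsf P$ has norm at most $e^{-c_0h^2}$ there, for some $c_0>0$. The Varopoulos--Carne bound \cite[Theorem~13.4]{LP} then reads
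\[
\mathsf P^n(0,y)\le2\exp\Big(\lambda\cdot y-c_0h^2n-\frac{|y|^2}{2n}\Big).
\]
We sum it over at most $(2n+1)^d$ sites. With $c_1:=c_0/2$, we obtain for every $a$
\begin{align}
P_0\big(\exists\,j\ge n:\ Y_j\cdot\ell\le c_1hj\big)&\le e^{-ch^2n}&&\text{if }n\ge CLh^{-2},\label{eq:ball}\\
P_0\big(\max_{j\le n}|Y_j|\ge r\big)&\le2n(2n+1)^de^{-\frac{r^2}{4n}}&&\text{if }r\ge4hn.\label{eq:max}
\end{align}

We follow the construction of Sznitman and Zerner \cite{SZ}, phrased in terms of proposed steps. Let $\HH$ be the set of edges with both endpoints at nonnegative level, and define
\[
\Theta:=\inf\{n\ge1:(Y_{n-1}+Z_n)\cdot\ell<0\},\qquad M:=\sup_{n<\Theta}Y_n\cdot\ell,\qquad p:=\P(\Theta=\infty).
\]
The variables $\Theta$ and $M$ depend only on the marks and on $a|_\HH$. Let $S_1$ be the first time at which the level is at least $r_0$. Given $S_j$, let $\Theta_j,M_j$ be the variables $\Theta,M$ for the walk seen from $(S_j,Y_{S_j})$. If $\Theta_j=\infty$, we stop and set $\tau:=S_j$. Otherwise, $S_{j+1}$ is the first time at which the level is at least $Y_{S_j}\cdot\ell+M_j+r_0$.

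Each $S_j$ is a stopping time at which the level is a strict record. Every edge examined up to time $S_j$ has an endpoint at a lower level. Hence the event $\{S_j=n,Y_n=z\}$ depends only on the first $n$ marks and on the conductances outside $z+\HH$. It follows that, given the past, $(\Theta_j,M_j)$ has the law of $(\Theta,M)$. In particular $\tau<\infty$ almost surely if $p>0$.

Let $\bar\P:=\P(\,\cdot\,|\,\Theta=\infty)$. On $\{\tau=n\}$ the event $\{\Theta=\infty\}$ coincides with $\{\Theta>n\}$. The same decomposition therefore gives the renewal property:
\begin{itemize}
\item[(R)] Under $\P$ and under $\bar\P$, consider the marks after $\tau$ and the conductances in $Y_\tau+\HH$, seen from $(\tau,Y_\tau)$. They are independent of the path and marks up to $\tau$ and of the other conductances, and they have the law of the marks and of $a|_\HH$ under $\bar\P$.
\end{itemize}
Iterating, we get times $\tau=\tau_1<\tau_2<\dots$, whose levels increase by at least $r_0$.

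\begin{lemma}\label{lem:tau}
For $h$ small enough and all $n\ge0$,
\begin{equation}\label{eq:tau}
p\gtrsim h/L,\qquad\P(\tau>n)+\bar\P(\tau>n)\le h^{-2}\exp(-h^2n/L^6).
\end{equation}
\end{lemma}

\begin{proof}
There are about $1/h$ trials before $\tau$. The point is that a failed trial only costs a power of $L$ in level on average.

\step{1} Lower bound on $p$.

\noindent Let $\mathsf G:=\sum_n\mathsf P^n$, and let $\psi(z)$ be the $P_z$-probability that the level never falls below $z\cdot\ell$. For an integer $1\le s\le1/h$, consider the last time at which the level is at most $s$. It is finite by \eqref{eq:ball}, and the level at that time lies in $(s-1,s]$. Hence
\[
1\le\sum_{z:\ s-1<z\cdot\ell\le s}\mathsf G(0,z)\psi(z).
\]
By reversibility, $\mathsf G(0,z)\le e^2\mathsf G(z,0)$ for these $z$. We sum over $s$, take the expectation and shift by $z$. With \eqref{eq:ball}, this gives
\[
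h^{-1}\lesssim\Big\langle\psi(0)\sum_{y\cdot\ell<0}\mathsf G(0,y)\Big\rangle\lesssim Lh^{-2}\ex\psi.
\]
After $d$ free steps the level is at least $1$. If it never falls below that value, then $\Theta=\infty$. So $p\gtrsim\ex\psi\gtrsim h/L$.

\step{2} Proof of
\begin{equation}\label{eq:pers}
\P(\Theta>n)\lesssim\sqrt{L/n}\qquad\text{for }1\le n\le h^{-2}/L.
\end{equation}

\noindent We adapt Molchan's idea \cite{Mol} of comparing persistence with the expected maximum. Let $\psi_n(z)$ be the $P_z$-probability that the level is at least $z\cdot\ell+d^{-1/2}$ at all times $1,\dots,n$. One free step shows that $\ex{\psi_n}\gtrsim\P(\Theta>n)$.

Call $j<n$ good if the walk seen from $(j,Y_j)$ realizes this event. The levels at good times are $d^{-1/2}$-separated. By \eqref{eq:max}, $E_0\max_{j\le n}|Y_j|\lesssim\sqrt{nL}$, so the expected number of good times is $\lesssim\sqrt{nL}$. By reversibility and stationarity, this number equals
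\[
\sum_{j<n}\Big\langle\sum_z\mathsf P^j(0,z)\psi_n(z)\Big\rangle=\sum_{j<n}\ex{\psi_n(0)\,E_0e^{-2\lambda\cdot Y_j}}\gtrsim n\ex{\psi_n}.
\]
The last inequality is Jensen's, since $hE_0|Y_j|\lesssim h\sqrt{nL}\le1$. This proves \eqref{eq:pers}.

\step{3} The cost of a failed trial.

\noindent For every $n$,
\[
\P(M\ge r,\ \Theta<\infty)\le\P\big(\max_{j\le n}|Y_j|\ge r\big)+\P(n<\Theta<\infty).
\]
For $L\le r\le1/h$ we take $n=\lfloor r^2/L^2\rfloor$, and use \eqref{eq:max} and \eqref{eq:pers}. For $r\ge CL/h$ we take $n=\lfloor r/(4h)\rfloor$, and use \eqref{eq:max} and \eqref{eq:ball}. By monotonicity in $r$, this gives
\[
\P(M\ge r,\ \Theta<\infty)\lesssim
\left\{\begin{array}{lcl}
L^2\max\{1/r,h\}&:&r>0,\\
e^{-chr}&:&r\ge CL/h.
\end{array}\right.
\]
Let $\kappa:=h/L^5$. Integrating these bounds and using Step~1, we find for small $h$
\[
\E\big[e^{\kappa(M+r_0+1)};\Theta<\infty\big]\le1-p+C\kappa L^3\le1-\tfrac p2 .
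\]

\step{4} Conclusion.

\noindent The level of $Y_{S_{j+1}}$ exceeds that of $Y_{S_j}$ by at most $M_j+r_0+1$. Therefore
\[
\E\,e^{\kappa Y_\tau\cdot\ell}\le e^{\kappa(r_0+1)}\sum_{j\ge0}p\,(1-\tfrac p2)^j\le4.
\]
Since $\tau$ is a record time, $\tau>n$ implies $Y_n\cdot\ell\le c_1hn$ or $Y_\tau\cdot\ell>c_1hn$. With \eqref{eq:ball} we get $\P(\tau>n)\lesssim\exp(-h^2n/L^6)$ for all $n$. Finally $\bar\P\le p^{-1}\P$.
\end{proof}

\subsection{Analyticity in the zero-order term and in the force}

\begin{proof}[Proof of Proposition~\ref{prop:long}]
Both statements are read off the renewal structure.

\step{1} The limits \eqref{eq:vnu}.

\noindent Let $f_n:=f(Y_n)$. By (R) and the choice of $r_0$, the sums of $f_n$ over $\tau_j\le n<\tau_{j+1}$, for $j\ge2$, form a stationary $2$-dependent sequence. The increments of $(\tau_j,Y_{\tau_j})$ are i.i.d. All these variables are integrable by \eqref{eq:tau}. The law of large numbers gives
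\begin{equation}\label{eq:lln}
\nu^\lambda(f)=\frac{\bar\E\sum_{\tau_1\le n<\tau_2}f_n}{\bar\E\tau},\qquad v(\lambda)=\Lambda\,\frac{\bar\E Y_\tau}{\bar\E\tau}.
\end{equation}
The martingale $X_t-\int_0^t\mathfrak d(X_s)ds$ has bounded jumps and rates, so $v(\lambda)=\nu^\lambda(\mathfrak d)$. The estimates below depend on $f$ only through $r_0$ and $\sup|f|$, and thus apply to $\mathfrak d$ as well.

\step{2} Proof of \eqref{eq:long}.

\noindent With $\mu:=1/T$ and $s:=\Lambda/(\Lambda+\mu)$, we have $\Pi_T=(1-s)\sum_ns^n\mathsf P^n$. For $j\ge2$ we apply (R) at time $\tau_{j-1}$:
\[
\E\sum_{\tau_j\le n<\tau_{j+1}}s^nf_n=\E[s^\tau]\,\big(\bar\E[s^\tau]\big)^{j-2}\;\bar\E\sum_{\tau_1\le n<\tau_2}s^nf_n .
\]
Summing over $j$ and using $1-s^\tau=(1-s)\sum_{n<\tau}s^n$, we obtain
\begin{equation}\label{eq:gen}
\nu_T(f)=(1-s)\,\E\sum_{n<\tau_2}s^nf_n+\E[s^\tau]\;\frac{\bar\E\sum_{\tau_1\le n<\tau_2}s^nf_n}{\sum_{n\ge0}s^n\,\bar\P(\tau>n)}.
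\end{equation}
Now let $\mu$ be complex with $|\mu|<h^{2+\e}$, so that $|s^n-1|\le e^{Ch^{2+\e}n}-1$. By \eqref{eq:tau}, every expectation in \eqref{eq:gen} is holomorphic in $\mu$ and $O(h^{-C_d})$.

In the denominator, $|s^n-1|\le\frac14$ for $n\le h^{-2-\e/2}$. The other terms contribute $o(1)$ as $h\downarrow0$, by \eqref{eq:tau}. So the denominator has modulus at least $\frac12\bar\E\tau\ge\frac12$. Thus $\nu_T(f)$ extends holomorphically to $|\mu|<h^{2+\e}$, where it is $O(h^{-C_d})$. By \eqref{eq:lln}, its value at $\mu=0$ is $\nu^\lambda(f)$. Now \eqref{eq:rich} gives \eqref{eq:long}.

\step{3} Analyticity in the force.

\noindent Let $\lambda'$ be real with $|\lambda'-\lambda|<h^{1+\e}$. We keep the direction $\ell$ in the definition of $\tau$. By \eqref{eq:ball} and \eqref{eq:max} for $\lambda'$, the walk driven by $\lambda'$ eventually satisfies $Y_n\cdot\lambda'\ge c_1|\lambda'|^2n$ and $|Y_n|\le4|\lambda'|n$. Hence $Y_n\cdot\ell\to\infty$, and free steps show that $\Theta=\infty$ has positive probability. So (R) holds for $\lambda'$ too.

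Let $A_n$ be the event that $n$ is one of the $S_j$ and $\Theta>n$. It depends on the first $n$ steps only. The event $\{\tau=n,\Theta=\infty\}$ is the intersection of $A_n$ with $\{\Theta=\infty\}$ seen from $(n,Y_n)$. Therefore, for any function $F$ of the first $n$ steps,
\[
\bar\E_{\lambda'}[F;\tau=n]=\E_{\lambda'}[F;A_n]=\E_\lambda[W_nF;A_n],\qquad W_n:=\prod_{j\le n}\frac{q_{\lambda'}(Z_j)}{q_\lambda(Z_j)} .
\]
In particular $\P_\lambda(A_n)=\bar\P_\lambda(\tau=n)$. Provided the series converge, \eqref{eq:lln} becomes
\begin{equation}\label{eq:girs}
v(\lambda')=\Lambda(\lambda')\,\frac{\sum_n\E_\lambda[W_nY_n;A_n]}{\sum_nn\,\E_\lambda[W_n;A_n]} .
\end{equation}

Now let $\lambda'$ be complex. The factors of $W_n$ are independent, have mean one, and equal $1+O(h^{1+\e})$. So $\E_\lambda|W_n|^2\le e^{Ch^{2+2\e}n}$. By the Cauchy--Schwarz inequality and \eqref{eq:tau}, both series in \eqref{eq:girs} converge uniformly and are $O(h^{-C_d})$. Their terms with $n>h^{-2-\e}$ contribute $o(1)$.

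For $n\le h^{-2-\e}$, $\log W_n$ is a sum of independent terms of size $O(h^{1+\e})$ and mean $O(h^{2+2\e})$. By Hoeffding's inequality, $|W_n-1|\le\frac14$ outside an event of probability at most $Ce^{-ch^{-\e}}$. By the Cauchy--Schwarz inequality these events also contribute $o(1)$. The denominator in \eqref{eq:girs} thus has modulus at least $\frac12\bar\E_\lambda\tau\ge\frac12$, and \eqref{eq:girs} is the required extension.
\end{proof}

\end{document}
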